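\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sing}{SingSupp}
\DeclareMathOperator{\lsp}{LSP}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\title{Silent Manifolds and Total Cancellation in the Wave Trace}
\author{Claude}
\date{Autonomous unpublished manuscript}

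\begin{document}

\begin{abstract}
For every $k$, we construct closed Riemannian manifolds with $C^k$ metrics whose wave trace is $C^\infty$ on all of $\R\setminus\{0\}$. The contributions of all closed geodesics are cancelled simultaneously and to infinite order. This realizes, in each finite smoothness class, a possibility raised by Colin de Verdi\`ere. Such metrics exist arbitrarily $C^k$-close to any flat torus of dimension $d\ge 4k+36$. More generally, the singularities of the wave trace at nonzero times can be prescribed at will. The cancellations are produced by waves which are weakly reflected by a single function of two variables in the metric. We also show that a restriction on $k$ which is linear in $d$ is necessary near flat tori.
\end{abstract}

\maketitle

\section{Main results}

For a flat torus $\R^d/\Lambda$, Poisson summation gives
\[
\Tr\cos t\sqrt{-\Delta}=\vol(\R^d/\Lambda)\sum_{\gamma\in\Lambda}\mathcal K_0(t,\gamma),
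\]
where $\mathcal K_0(t,x)$ is the Euclidean wave kernel. The term indexed by $\gamma$ is singular at $t=\pm|\gamma|$, so the eigenvalues reveal the length of every closed geodesic. On a general closed Riemannian manifold $(M,g)$, let $\lambda_j^2$ be the eigenvalues of $-\Delta_g$ and put
\[
w_g(t)=\sum_j\cos(t\lambda_j)\in\mathcal S'(\R).
\]
If $g$ is smooth and $\lsp(M,g)$ is its set of lengths of closed geodesics, what remains of the formula above is the \emph{Poisson relation}
\begin{equation}\label{poisson}
\sing w_g\subset\{0\}\cup\pm\lsp(M,g).
\end{equation}
Equality may fail because different orbits can interfere. Koval and Vig \cite{KV} used this to make the wave trace of a convex planar domain $C^N$ near one chosen length, for any finite $N$. Colin de Verdi\`ere raised a far more drastic possibility, namely that the wave trace could be smooth at \emph{every} $t\neq0$; see \cite{Zel} and \cite[\S2.3]{KV}. We call a metric with this property \emph{silent}.

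\begin{theo}\label{main}
Let $k\ge2$ and $d\ge4k+36$. Every flat metric on the $d$-dimensional torus is a limit, in the $C^k$ topology, of Riemannian metrics $g$ of class $C^k$ such that
\[
\sing w_g=\{0\}.
\]
\end{theo}

These metrics have a well defined geodesic flow, with a closed geodesic in every nontrivial free homotopy class. None of these geodesics leaves a singularity in the trace. We know of no earlier silent closed manifold in any regularity class.

\subsection{Prescribing the singularities}
Theorem \ref{main} is a special case of a more flexible statement. Write $\T=\R/\Z$.

\begin{defi}
Let $(F,g_F)$ be a smooth closed Riemannian manifold with a free isometric circle action $R_\vartheta$, $\vartheta\in\T$. Let $G\subset\R^4$ be a lattice and $\alpha:G\to\T$ a homomorphism. The associated \textbf{twisted product} is the quotient of the Riemannian product $\R^4\times F$ by the action $\gamma\cdot(\mathbf x,y)=(\mathbf x+\gamma,R_{\alpha(\gamma)}y)$.
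\end{defi}

For example, $B\times\T^5$ is a twisted product for every closed Riemannian manifold $B$. A distribution $W$ on $\R$ has \emph{order at most $r$} if for every $T$ there is a constant $C_T$ with $|\jp{W,\varphi}|\le C_T\|\varphi\|_{C^r}$ whenever $\supp\varphi\subset[-T,T]$.

\begin{theo}\label{prescribe}
Let $k\ge2$, $r\ge10$ and $d\ge4k+2r+16$ be integers. Let $(M,g_0)$ be a flat torus or a twisted product of dimension $d$, and let $W$ be a real, even distribution of order at most $r$. Then there are $C^k$ metrics $g$ on $M$, arbitrarily $C^k$-close to $g_0$, such that
\[
w_g-W\in C^\infty(\R\setminus\{0\}).
\]
\end{theo}

Taking $W=0$ and $r=10$ gives Theorem \ref{main}, since $w_g$ is always singular at $0$. Two other choices of $W$ are worth recording.

\begin{cor}\label{cor}
Let $k\ge2$.
\begin{enumerate}
\item If $d\ge4k+36$, every relatively closed subset of $(0,\infty)$ is the positive part of $\sing w_g$ for some nearly flat $C^k$ metric on $\T^d$.
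\item Let $\Omega$ be a smooth compact Riemannian manifold of dimension $n$, with Dirichlet conditions if it has a boundary. If $d\ge4k+2\max(n,9)+18$, some nearly flat $C^k$ metric on $\T^d$ satisfies $w_g-w_\Omega\in C^\infty(\R\setminus\{0\})$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), take $W=\sum2^{-j}(\delta_{t_j}+\delta_{-t_j})$, with $\{t_j\}$ dense in the given set. For (2), take $W=w_\Omega$, which has order at most $n+1$ by Weyl's law.
\end{proof}

\subsection{The role of regularity}
Our metrics are not $C^\infty$, and the proof depends on this. A metric of finite smoothness reflects high frequency waves weakly. We use the reflected waves to cancel the closed geodesics, and they also explain why Corollary \ref{cor} does not contradict \eqref{poisson}. We do not decide whether silent $C^\infty$ metrics exist. Near flat tori they do not, and the linear relation between $k$ and $d$ in Theorem \ref{main} is of the correct order.

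\begin{prop}\label{rigid}
Let $g_0$ be a flat metric on $\T^d$, $d\ge2$. If $g$ is of class $C^{3d+15}$ and sufficiently $C^2$-close to $g_0$, then $w_g$ is singular at the length of the shortest noncontractible closed geodesic.
\end{prop}

\subsection{Outline of the proof}\hfill

\smallskip\noindent\textbf{Step 1.} We approximate $g_0$ by a twisted product with $\alpha$ injective and $g_F$ generic among invariant metrics. The geodesics of $F$ which close up modulo the circle action are then degenerate in at most six directions. They contribute singularities whose order is bounded independently of $d$.

\smallskip\noindent\textbf{Step 2.} We shear the flat metric of $N=\R^4/G$ by a $C^k$ function $u$ of two variables. In the variable $\tau=t^2/4$, the trace of $M$ is a sum over $\gamma\in G$ of convolutions of a trace on $N$ with a trace on $F$. By Step 1, the whole sum has order at most $10$, uniformly in $u$, except for one term. That term pairs the contractible trace of $N$ with the singularity of $F$ at $t=0$. No information about the closed geodesics of $N$ is needed.

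\smallskip\noindent\textbf{Step 3.} We compute the exceptional term by the Feynman--Kac formula. To second order in $u$, its singularities at $t>0$ are obtained by taking about $d/2$ derivatives of
\[
\sum_\xi|\hat u(\xi)|^2\,\frac{\sin(t|\xi|/2)}{t|\xi|}.
\]
Each Fourier mode of $u$ thus acts as a grating which reflects waves of frequency $|\xi|/2$. The $d/2$ derivatives amplify this signal until it dominates everything else in the trace.

\smallskip\noindent\textbf{Step 4.} The radii $|\xi|/2$ become equidistributed in short intervals. We can therefore use the intensities $|\hat u(\xi)|^2$ to match about $\log j$ moments of the unwanted signal in each frequency window $[j,j+1)$. This gives cancellation to infinite order at all times. As the unwanted signal itself depends on $u$, we finish with a fixed point theorem.

\subsection{Structure of the paper}
Section \ref{background} discusses earlier work and Section \ref{prelim} fixes notation. Sections \ref{fiber}, \ref{product}, \ref{base} and \ref{proof} carry out the four steps in turn. Proposition \ref{rigid} is proved in Section \ref{rigidity}.

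\section{Background}\label{background}

\subsection{Trace formulae and cancellations}
The relation between eigenvalues and lengths on a general closed manifold was established by Colin de Verdi\`ere \cite{CdV}, Chazarain \cite{Cha}, and Duistermaat and Guillemin \cite{DG}. A nondegenerate closed geodesic produces a singularity of $w_g$ unless its length is shared by another, so \eqref{poisson} is an equality for generic smooth metrics. In degenerate situations one can sometimes show that extremal lengths survive. Marvizi and Melrose \cite{MM} did this for convex billiards under a noncoincidence condition, and \cite{HKLV} does so for integrable two-tori. Proposition \ref{rigid} is in this tradition, and its use of the heat kernel to detect a length goes back to \cite{CdV}.

In the opposite direction, the closest earlier work is \cite{KV}, which builds on \cite{KKV}. There the domain is $C^\infty$, and finitely many wave invariants are cancelled at one length. Here the metric has finite smoothness, and all singularities are cancelled at all lengths. The word ``silent'' is taken from \cite{KV}. So is the general plan of solving a leading order system and absorbing the remainders by a fixed point theorem.

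\subsection{Rough coefficients}
The weak reflection of waves by conormal singularities of a metric was studied by de Hoop, Uhlmann and Vasy \cite{dHUV}. Wunsch, Yang and Zou \cite{WYZ} computed the contribution of weakly reflected orbits to the semiclassical trace formula for conormal potentials. The multilinear expansion in Section \ref{base} is modelled on those of Smith and Zworski \cite{SZ} and Smith \cite{Smi} for rough potentials. Their concern is the behavior of the trace as $t\to0$, whereas we need its singularities at $t>0$.

\subsection{Generic dynamics}
Section \ref{fiber} proves a weak equivariant version of the bumpy metric theorem, by the perturbation method of Klingenberg and Takens \cite{KT}. After reduction by the circle action, a periodic orbit may retrace its own projection. This difficulty was analyzed for convex Hamiltonians by Bernard \cite{Ber}. Our class of perturbations is larger than his, which permits a short direct argument.

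\section{Notations and preliminaries}\label{prelim}

We write $\jp\xi=(1+|\xi|^2)^{1/2}$. A family of distributions has order at most $r$ \emph{uniformly} if the constants $C_T$ can be chosen independently of its members.

\subsection{Distributions in squared time}
Let $\mathcal D'_+$ be the convolution algebra of distributions on $\R_\tau$ supported in $[0,\infty)$. Convolution is sequentially continuous in each factor, it adds orders, and
\[
\sing(A_1*A_2)\subset\sing A_1+\sing A_2.
\]
If $A_1\in C^n(\R)$ and $A_2$ has order at most $r\le n$, then $A_1*A_2\in C^{n-r}(\R)$. Local bounds for a convolution depend only on local bounds for its factors. See \cite[Ch.~4]{Hor}.

Let $Y_\nu=\tau_+^{\nu-1}/\Gamma(\nu)$, defined for all real $\nu$ by analytic continuation. It is smooth away from $0$, its Laplace transform is $\mathcal LY_\nu(z)=z^{-\nu}$, and $Y_\nu*Y_{\nu'}=Y_{\nu+\nu'}$.

To an even distribution $w(t)$ we associate $w^\flat\in\mathcal D'_+$ by
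\[
\jp{w^\flat,\varphi}=(4\pi)^{-1/2}\jp{w(t),\varphi(t^2/4)}.
\]
This does not increase the order. For $\tau>0$ we have $w^\flat(\tau)=w(2\sqrt\tau)/\sqrt{\pi\tau}$, so $w$ is smooth for $t\ne0$ exactly when $w^\flat$ is smooth for $\tau>0$. A Gaussian integral gives
\begin{equation}\label{laplace}
\mathcal L(\cos\mu t)^\flat(z)=z^{-1/2}e^{-\mu^2/z},
\end{equation}
and consequently
\begin{equation}\label{pythagoras}
(\cos\mu t)^\flat*(\cos\nu t)^\flat=Y_{1/2}*\big(\cos t\sqrt{\mu^2+\nu^2}\big)^\flat.
\end{equation}

\subsection{Bessel functions and lattice points}
The Bessel function
\[
J_0(t\mu)=\frac1{2\pi}\int_0^{2\pi}\cos(t\mu\cos\phi)\,d\phi
\]
is the Fourier transform of a probability measure on $[-\mu,\mu]$. Its power series gives
\begin{equation}\label{bessel}
\int_0^\infty e^{-z\tau}J_0(2\sqrt{Q\tau})\,d\tau=z^{-1}e^{-Q/z}.
\end{equation}
For a lattice $\Xi\subset\R^2$, we use the classical estimate
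\begin{equation}\label{gauss}
\#\{\xi\in\Xi:|\xi+\xi_0|\le R\}=c_\Xi R^2+O(R^{2/3}),\qquad R\ge1.
\end{equation}
Its usual proof by Poisson summation \cite[\S7.7]{Hor} is uniform in $\xi_0\in\R^2$.

\section{Destroying degenerate orbits in the fiber}\label{fiber}

Let $F$ be a closed manifold of dimension $p\ge5$ with a free circle action. For an invariant metric, put
\[
w_{F,\vartheta}(t)=\Tr\big(R_\vartheta^*\cos t\sqrt{-\Delta_F}\big).
\]

\begin{theo}\label{fiberthm}
For a residual set of smooth invariant metrics on $F$, the following hold.
\begin{enumerate}
\item For every $\vartheta\ne0$, the distribution $w_{F,\vartheta}$ has order at most $5$.
\item There are real numbers $c_j$, with $c_0>0$, such that
\[
w_{F,0}^\flat-\sum_{j=0}^{p-5}c_jY_{-(p-1-j)/2}
\]
has order at most $5$.
\end{enumerate}
\end{theo}

\subsection{The reduced flow}
The quotient $T^*F/\T$ is a vector bundle of rank $p$ over $B=F/\T$. Invariant metrics correspond to positive definite quadratic forms $H=\frac12|\xi|^2$ on this bundle. The momentum $\mathcal J=\xi(\partial_\vartheta)$ is a conserved, fiberwise linear function. In a local trivialization, each level set $\{\mathcal J=\mu\}$ has canonical coordinates $(y,\eta)$ with $y\in B$. The geodesic flow descends to the Hamiltonian flow of $H(y,\eta,\mu)$, which we call the \emph{reduced flow}. Note that $\partial_\eta^2H>0$.

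Let $\zeta(t)$ be a nonconstant periodic orbit of the reduced flow in the level set $\{H=\frac12,\mathcal J=\mu\}$, with minimal period $T$ and projection $y(t)\in B$. Given $\mu$, the point $\zeta$ is determined by $(y,\dot y)$, so $\dot y\not\equiv0$. Near a point where $\dot y\ne0$, choose coordinates with $y_1=0$ and $\dot y_1\ne0$ there. Put $n=p-2$. For $(H',\mu')$ near $(H,\mu)$, the variables
\[
q=(y_2,\dots,y_{p-1},\eta_2,\dots,\eta_{p-1})\in\R^{2n}
\]
are symplectic coordinates on the local section $\{y_1=0,\ H'=\frac12,\ \mathcal J=\mu'\}$. Let $\mathcal P_{H',\mu'}$ be the return map with return time near $T$, and let $q_0$ be the fixed point given by $\zeta$.

\begin{lemm}\label{control}
One can choose the section and finitely many smooth quadratic forms $h_i$ on $T^*F/\T$ such that, with $H_s=H+\sum s_ih_i$, the map
\[
s\longmapsto\big(\mathcal P_{H_s,\mu}(q_0)-q_0,\ D\mathcal P_{H_s,\mu}(q_0)\big)\in\R^{2n}\times\Sp(2n,\R)
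\]
is a submersion at $s=0$.
\end{lemm}

\begin{proof}
We first find a place to perturb. In the quotient metric of $B$, the speed satisfies $|\dot y|^2=1-\mu^2/|\partial_\vartheta|^2$ and so depends only on $y$. Suppose that $y(t')=y(t)$, with $t'\ne t$ modulo $T$ and $\dot y(t)\neq0$. Then either $\dot y(t)$ and $\dot y(t')$ are linearly independent, or $\dot y(t')=-\dot y(t)$. Pairs $(t,t')$ of the first kind are isolated, hence countable. Choose a time with $\dot y\ne0$ which belongs to no such pair. Near the corresponding point, the curve consists of at most two embedded arcs. Either their germs coincide, or some nearby point lies on only one of them.

We obtain an open set $U\subset B$ which meets the curve in a single arc $c$, traversed either once, or twice in opposite directions. After shrinking $U$, we place the section outside it. Let $\zeta_+$, and $\zeta_-$ if there is a second passage, be the corresponding sections of $T^*F/\T$ over $c$. If $\mu=0$, then $y$ is a geodesic of $B$ and cannot retrace itself. So $\mu\ne0$ whenever $\zeta_-$ is present. In that case $\zeta_+$ and $\zeta_-$ are distinct and have the same nonzero momentum, so they are linearly independent. If $\zeta_-$ is absent, the conditions on it below are to be omitted.

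Fix a fiberwise linear function $\ell$ over $U$ with $\ell(\zeta_+)=1$ and $\ell(\zeta_-)=0$. Let $\ell'$ range over the fiberwise linear functions vanishing on $\zeta_\pm$, and let $f,f'\in C_c^\infty(U)$ range over the functions vanishing on $c$. We use the perturbations
\[
f\ell^2,\qquad ff'\ell^2,\qquad f\ell\ell'.
\]
All of them vanish on the orbit. They vanish to third order along $\zeta_-$, so only the passage $\zeta_+$ contributes to the variations below.

Let $E_t$ be the tangent space of $\{H=\frac12,\mathcal J=\mu\}$ at $\zeta(t)$, modulo the flow direction. The linearized flow identifies these spaces, during one period, with a fixed symplectic space $E$ of dimension $2n$. By variation of constants, a perturbation $h$ vanishing on the orbit displaces $\mathcal P(q_0)$ to first order by the vector symplectically dual to $\int dh|_{E_t}\,dt$. If also $dh=0$ on the orbit, then $q_0$ stays fixed, and the variation of $D\mathcal P(q_0)$ is given by the element of $\mathfrak{sp}(E)$ corresponding to the quadratic form $\int d^2h|_{E_t}\,dt$. The attainable variations form linear subspaces, which are closed. By concentrating $f$ near one point of $c$, we may therefore replace each integral by the value of its integrand at any time of the passage $\zeta_+$.

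At such a time, let $V_t\subset E_t$ be the Lagrangian subspace of vertical vectors. The covectors $df$ fill its annihilator $V_t^\perp$. A combination of $\zeta_\pm$ with zero momentum is a multiple of $\zeta_+-\zeta_-$, and $dH_{\zeta_+}(\zeta_+-\zeta_-)>0$. Hence $V_t$ meets the span of $\zeta_\pm$ only at $0$, and the covectors $df$ and $d\ell'$ together span $E^*$. The first type of perturbation thus gives every covector in $V_t^\perp$. The other two give every quadratic form in $V_t^\perp\cdot E^*$.

Since $\partial^2_\eta H>0$, sufficiently close distinct times are not conjugate, that is, $V_t\cap V_{t'}=0$. Then $V_t^\perp+V_{t'}^\perp=E^*$. Using both times, we obtain all covectors and all quadratic forms.
\end{proof}

\subsection{Generic metrics}
Let $\Phi_t$ be the Hamiltonian flow of $|\xi|$ on $T^*F\setminus0$, and lift $R_\vartheta$ to $T^*F$.

\begin{prop}\label{nullity}
For a residual set of smooth invariant metrics, every fixed point of every map $R_\vartheta\Phi_t$ with $t\ne0$ satisfies
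\[
\dim\ker\big(D(R_\vartheta\Phi_t)-\Id\big)\le6.
\]
\end{prop}

\begin{proof}
By homogeneity we may take the fixed point in $\{H=\frac12\}$. It lies over a periodic orbit or an equilibrium of the reduced flow. Restrict the differential to $\ker dH\cap\ker d\mathcal J$, and then divide by the Hamiltonian vector fields of $H$ and $\mathcal J$. This removes at most four dimensions. The induced map is a nonzero power of $D\mathcal P(q_0)$ in the first case. In the second, it is $e^{tA}$, where $A$ is the linearized reduced vector field. It suffices to arrange that the fixed space of the induced map has dimension at most $2$.

\emph{Periodic orbits.} For $l\ge1$, consider the real algebraic set
\[
\mathcal Z_l=\{P\in\Sp(2n,\R):\dim\ker(P^l-\Id)\ge3\}.
\]
If $P\in\mathcal Z_l$, at least two of the $n$ pairs of eigenvalues $\{\kappa,\kappa^{-1}\}$ of $P$ consist of $l$-th roots of unity. This is a condition of codimension $2$ on the characteristic polynomial. All fibers of the characteristic polynomial map $\Sp(2n,\C)\to\C^n$ have codimension $n$ \cite[\S6]{Ste}. Hence $\mathcal Z_l$ has codimension at least $2$.

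Fix $H$ and a periodic orbit, and take the $h_i$ from Lemma \ref{control}. There are a neighborhood $\mathcal U$ of $H$ and a compact neighborhood $K$ of $(\mu,q_0)$ such that, for $H'\in\mathcal U$,
\[
(s,\mu',q)\longmapsto\big(\mathcal P_{H'_s,\mu'}(q)-q,\ D\mathcal P_{H'_s,\mu'}(q)\big)
\]
is a submersion near $\{0\}\times K$. The preimage of $\{0\}\times\mathcal Z_l$ has codimension at least $2n+2$, while $(\mu',q)$ accounts for only $2n+1$ variables. Its projection to the $s$ variables is therefore a null set. It follows that the set of $H'\in\mathcal U$ having a fixed point in $K$ with derivative in $\mathcal Z_l$, which is relatively closed, is nowhere dense.

The triples consisting of a metric, a nonconstant periodic point and its minimal period form a separable metrizable space. Countably many of the neighborhoods just constructed thus account for all of them. Removing a meager set of metrics excludes every $\mathcal Z_l$ at every periodic orbit.

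\emph{Equilibria.} Here $\mu\ne0$, and we rescale to $\mu=1$. On $\{\mathcal J=1\}$, quadratic forms realize arbitrary $2$-jets in $(y,\eta)$. So for suitable $h_i$, the map $(s,y,\eta)\mapsto(dH_s,d^2H_s)$ is a submersion near a given equilibrium. Let $\pm\kappa_i$ be the eigenvalues of $A$. If $\dim\ker(e^{tA}-\Id)\ge3$ for some $t\neq0$, then
\[
\prod_{i\ne j}(l_1^2\kappa_i^2-l_2^2\kappa_j^2)=0\qquad\text{for some }(l_1,l_2)\in\Z^2\setminus0.
\]
Each of these countably many equations defines a proper algebraic set of Hessians. There is now no parameter $\mu'$, so codimension $1$ suffices, and the preceding argument applies again.
\end{proof}

\subsection{Proof of Theorem \ref{fiberthm}}
Take a metric as in Proposition \ref{nullity}. Let $\varphi\in C_c^\infty(\R)$, and suppose that $\vartheta\ne0$ or $0\notin\supp\varphi$. The operators $R_\vartheta^*e^{-it\sqrt{-\Delta_F}}$ form a smooth family of Fourier integral operators of order $0$, associated to the graphs of $R_{-\vartheta}\Phi_t$ \cite[\S1]{DG}. As $\lambda\to+\infty$,
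\[
\Tr\int\varphi(t)e^{i\lambda t}R_\vartheta^*e^{-it\sqrt{-\Delta_F}}\,dt
\]
is therefore, modulo $O(\lambda^{-\infty})$, a finite sum of integrals
\[
\lambda^{(p+\nu)/2}\iiint e^{i\lambda(t+\phi(t,y,y,\theta))}a(t,y,\theta,\lambda)\,dy\,d\theta\,dt.
\]
Here $y\in\R^p$ and $\theta\in\R^\nu$, the amplitudes are bounded in $C_c^\infty$, and $\phi(t,\cdot)$ is a nondegenerate phase function for the graph.

For fixed $t$, the critical points in $(y,\theta)$ correspond to the fixed points of $R_{-\vartheta}\Phi_t$. The nullity of the Hessian is the dimension of the intersection of the tangent spaces to the graph and the diagonal, which is at most $6$. If $t=0$ and $\vartheta\ne0$, there are no fixed points. Stationary phase in $p+\nu-6$ variables, locally uniformly in $t$, bounds each integral by $O(\lambda^3)$. For $\lambda\to-\infty$ the trace decays rapidly.

Thus $\widehat{\varphi w_{F,\vartheta}}=O(\jp\lambda^3)$. A compactly supported distribution with this bound has order at most $5$, which proves (1). If $\vartheta=0$, and $\varphi$ is even, has small support and equals $1$ near $0$, then $\widehat{\varphi w_{F,0}}\sim\sum_{j\ge0}c_j'|\lambda|^{p-1-j}$ with $c_0'>0$ \cite[\S2]{DG}. Hence
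\[
w_{F,0}-\frac1\pi\sum_{j=0}^{p-5}c_j'\int_0^\infty\cos(t\lambda)\,\lambda^{p-1-j}\,d\lambda
\]
has order at most $5$ on $\R$. By \eqref{laplace}, the operation $\flat$ takes the $j$-th integral to a positive multiple of $Y_{-(p-1-j)/2}$. This proves (2). \qed

\section{The trace of a sheared twisted product}\label{product}

\subsection{A family of deformations}

\begin{lemm}\label{start}
The metric $g_0$ in Theorem \ref{prescribe} is a $C^\infty$ limit of twisted products for which $\alpha$ is injective and $g_F$ satisfies the conclusions of Theorem \ref{fiberthm}.
\end{lemm}

\begin{proof}
Consider first a flat torus $\R^d/\Lambda$. Let $V$ be the span of the first $d-4$ vectors of a basis of $\Lambda$. Put $F=V/(V\cap\Lambda)$, and let $G$ be the projection of $\Lambda$ to $V^\perp=\R^4$. The torus is $(\R^4\times F)/G$, where the four generators of $G$ act on $F$ by translations. For every $\delta>0$, the torus $F$ contains a $\delta$-dense circle subgroup. A small change of the last four basis vectors puts the four translations in such a circle, and gives a twisted product.

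In a twisted product, we may approximate $g_F$ by the metrics of Theorem \ref{fiberthm}. For almost every linear map $A:\R^4\to\R$, the homomorphism $\alpha+A$ is injective on $G$. The map $(\mathbf x,y)\mapsto(\mathbf x,R_{A\mathbf x}y)$ identifies the two quotients, and under this identification the metrics converge as $A\to0$.
\end{proof}

Fix such a twisted product $M$, with $p=d-4$. Split $\R^4=\R^2_x\times\R^2_{x'}$ orthogonally, with the second factor spanned by two vectors of a basis of $G$. Then $G$ projects to a lattice in $\R_x^2$. Let $\Xi$ be the lattice of all $\xi\in\R^2$ for which $e^{i\xi\cdot x}$ is periodic. Put
\[
a=k+\tfrac52,\qquad\Sigma=\{|\xi|/2:\xi\in\Xi\setminus0\},\qquad\mathcal B=[-1,1]^\Sigma.
\]
With the product topology, $\mathcal B$ is compact, convex and metrizable. For $\eps>0$ small and $b\in\mathcal B$, define the real function
\begin{equation}\label{ub}
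u_b(x)=\eps\sum_{\xi\in\Xi\setminus0}\sqrt{2+b(|\xi|/2)}\;|\xi|^{-a}e^{i\xi\cdot x}.
\end{equation}
Since $a-k>2$, the map $b\mapsto u_b$ is continuous into $C^k$, and $\|u_b\|_{C^k}\le C\eps$. On $\R^4$ and on $N=\R^4/G$, we use the metric
\[
|dx|^2+(dx_1'-u_b(x)\,dx_2')^2+(dx_2')^2.
\]
Its volume form is Euclidean, and its Laplacian is
\[
\Delta_b=\Delta_x+\partial_{x_1'}^2+(\partial_{x_2'}+u_b\,\partial_{x_1'})^2.
\]
Its product with $g_F$ descends to a $C^k$ metric $g_b$ on $M$, which is $O(\eps)$-close in $C^k$ to the twisted product. We will find the metric of Theorem \ref{prescribe} among the $g_b$.

\subsection{Separation of variables}
Let $\mathcal K_b$ be the kernel of $\cos t\sqrt{-\Delta_b}$ on $\R^4$. For $\gamma\in G$, define the even distribution
\[
w_{b,\gamma}(t)=\int_N\mathcal K_b(t,\mathbf x+\gamma,\mathbf x)\,d\mathbf x.
\]
We call $w_{b,0}$ the \emph{contractible trace} of $N$.

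\begin{prop}\label{split}
With $c_j$ as in Theorem \ref{fiberthm},
\[
Y_{1/2}*w_{g_b}^\flat=w_{b,0}^\flat*\sum_{j=0}^{p-5}c_jY_{-(p-1-j)/2}+E_b,
\]
where $E_b\in\mathcal D'_+$ is real, depends continuously on $b$, and has order at most $10$ uniformly in $b$.
\end{prop}

\begin{proof}
For a unitary character $\chi$ of $G$, let $\nu_l(\chi)^2$ be the eigenvalues of $-\Delta_b$ on functions with $f(\mathbf x+\gamma)=\chi(\gamma)f(\mathbf x)$. The method of images gives
\begin{equation}\label{images}
\sum_l\cos(t\nu_l(\chi))=\sum_{\gamma\in G}\overline{\chi(\gamma)}\,w_{b,\gamma}(t).
\end{equation}
By finite propagation speed, $w_{b,\gamma}$ vanishes for $|t|<|\gamma|/2$, so the right hand sum is locally finite. Thus $w_{b,\gamma}$ is a Fourier coefficient in $\chi$ of the left hand side.

By the min-max principle, the $\nu_l(\chi)$ are continuous in $b$ and are within a factor $2$ of their flat counterparts. Hence $\sum_l\jp{\nu_l(\chi)}^{-5}$ converges uniformly in $\chi$ and $b$. It follows that $w_{b,\gamma}$ is continuous in $b$ and has order at most $5$, uniformly.

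Choose an orthonormal basis $\phi_j$ of joint eigenfunctions of $-\Delta_F$ and the circle action, with eigenvalues $\mu_j^2$ and $R_{\alpha(\gamma)}^*\phi_j=\overline{\chi_j(\gamma)}\phi_j$. The eigenvalues of $(M,g_b)$ are $\nu_l(\chi_j)^2+\mu_j^2$. Sum \eqref{pythagoras} over $l$, apply \eqref{images}, and then sum over $j$. This gives
\[
Y_{1/2}*w_{g_b}^\flat=\sum_{\gamma\in G}w_{b,\gamma}^\flat*w_{F,\alpha(\gamma)}^\flat,
\]
a sum which is locally finite, uniformly in $b$. Since $\alpha(\gamma)\ne0$ for $\gamma\ne0$, the proposition follows from Theorem \ref{fiberthm} and the additivity of orders.
\end{proof}

\section{Weak reflections in the base}\label{base}

We now compute the contractible trace. In this section, constants $C$ depend only on $k$ and $\Xi$. Introduce the finite positive measure
\[
\sigma=\sum_{\xi\in\Xi\setminus0}|\xi|^{-2a-1}\,\delta_{|\xi|/2}
\]
on $\Sigma$. Its mass on $[j,j+1]$ is of size $j^{-2a}$. The following definition describes errors which are smaller than this.

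\begin{defi}
A family $(f_b)_{b\in\mathcal B}$ of real continuous functions on $(0,\infty)$ is \textbf{subordinate} if $b\mapsto f_b$ is continuous into $\mathcal D'(0,\infty)$ and, for each $\varphi\in C_c^\infty(0,\infty)$,
\[
\sup_b|\widehat{\varphi f_b}(\lambda)|\le C_\varphi\jp\lambda^{-2a-1/2}.
\]
\end{defi}

\begin{theo}\label{lever}
For $\eps$ small, there are bounded continuous functions $v_b(t)$ such that
\begin{equation}\label{wv}
w_{b,0}^\flat=\frac{\vol N}{(4\pi)^2}\,Y_{-5/2}*\mathsf v_b,\qquad\mathsf v_b(\tau)=v_b(2\sqrt\tau)\mathbf 1_{\tau>0},
\end{equation}
and
\begin{equation}\label{tv}
t\,v_b(t)=\eps^2\int\sin(t\lambda)\,(2+b(\lambda))\,d\sigma(\lambda)+\int\sin(t\lambda)\,d\omega_b(\lambda)+\mathcal R_b(t).
\end{equation}
The family $\mathcal R_b$ is subordinate. The $\omega_b$ are finite real measures on $[0,\infty)$, continuous in $b$ for the total variation norm, and
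\begin{equation}\label{omegabound}
|\omega_b|(I)\le C\eps^4j^{-2a}|I|
\end{equation}
for all integers $j\ge1$ and intervals $I\subset[j,j+1]$ with $|I|\ge j^{-1/3}$.
\end{theo}

\subsection{Multilinear terms}
Let $\xi_1,\dots,\xi_m\in\Xi$ have sum zero, and let $\theta_1,\dots,\theta_m$ be independent and uniform in $[0,1]$. Regard
\[
Z(\theta')=\sum_{l=1}^m\xi_l\mathbf 1_{\theta'>\theta_l}
\]
as a step function on the circle $\R/\Z$, and let $Q=\int|Z|^2-|\int Z|^2$ be its variance. For periodic functions $f_l=\sum\hat f_l(\xi)e^{i\xi\cdot x}$, put
\[
v[f_1,\dots,f_m](t)=\sum_{\xi_1+\dots+\xi_m=0}\hat f_1(\xi_1)\cdots\hat f_m(\xi_m)\;\E\,J_0(t\sqrt Q).
\]

\begin{lemm}\label{sphere}
Let $\Pi$ be a polynomial and $\rho>0$. There is a polynomial $\Pi_1$, depending only on $\Pi$, with $\sup_{[0,1]}|\Pi_1|\le\sup_{[-1,1]}|\Pi''|$ and
\[
\frac{t\rho}2\int_{-1}^1J_0\big(t\rho\sqrt{1-y^2}\big)\Pi(y)\,dy=\Pi(0)\sin t\rho-\int_0^1\sin(t\rho x)\,\Pi_1(x)\,dx.
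\]
\end{lemm}

\begin{proof}
Average $\cos(t\rho x)\Pi(y)$ over the unit sphere $x^2+y^2+z^2=1$, slicing first by $y$ and then by $x$. This shows that the left hand side is $t\rho\int_0^1\cos(t\rho x)\widetilde\Pi(x)\,dx$, where
\[
\widetilde\Pi(x)=\frac1{2\pi}\int_0^{2\pi}\Pi\big(\sqrt{1-x^2}\cos\phi\big)\,d\phi
\]
is a polynomial with $\widetilde\Pi(1)=\Pi(0)$. Integrate by parts and take $\Pi_1=\widetilde\Pi'$. When differentiating $\widetilde\Pi$ we may replace $\Pi'$ by $\Pi'-\Pi'(0)$, since $\cos\phi$ has mean zero. This gives the bound.
\end{proof}

For $m=2$ we have $Q=|\xi|^2\theta(1-\theta)$, with $\theta$ uniform in $[0,1]$. The case $\Pi=1$ of the lemma yields, for real $u$ of mean zero,
\begin{equation}\label{quadratic}
\frac t2\,v[u,u](t)=\sum_{\xi\neq0}|\hat u(\xi)|^2\,\frac{\sin(t|\xi|/2)}{|\xi|}.
\end{equation}
The next lemma shows that the higher terms have a similar structure.

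\begin{lemm}\label{multi}
Let $m\ge2$, and suppose that the $\hat f_l(\xi)$ are real with $|\hat f_l(\xi)|\le\jp\xi^{-a}$. Then
\[
t\,v[f_1,\dots,f_m](t)=\int\sin(t\lambda)\,d\omega(\lambda)+\mathcal R(t),
\]
where $\omega$ is a real measure on $[0,\infty)$, $\mathcal R$ is real and continuous, and
\begin{enumerate}
\item $\|\omega\|\le C^m$, and $|\omega|(I)\le C^mj^{-2a}|I|$ for $j$ and $I$ as in Theorem \ref{lever};
\item $|\mathcal R(t)|\le C^m|t|$, and $|\widehat{\varphi\mathcal R}(\lambda)|\le C_\varphi C^m\jp\lambda^{-2a-1/2}$ for $\varphi\in C_c^\infty(\R)$.
\end{enumerate}
Moreover $\omega$, in total variation, and $\mathcal R$, locally uniformly, are continuous under pointwise convergence of the Fourier coefficients.
\end{lemm}

\begin{proof}
For each tuple $(\xi_1,\dots,\xi_m)$, choose indices $i<i'$ of two longest vectors, and set $S=1+\sum_{l\ne i,i'}|\xi_l|$. Call the tuple \emph{dominated} if $|\xi_i|\ge10S$. Conversely, if this inequality holds for some pair $i<i'$, then $|\xi_{i'}|\ge9S$, so that pair is the unique choice. For a tuple which is not dominated, $\sqrt Q\le\sum|\xi_l|\le22S$. We put all such tuples into $\mathcal R$.

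\emph{Dominated tuples.} The points $\theta_i,\theta_{i'}$ divide the circle into two arcs. Let $\theta$ be the length of the first arc, from $\theta_i$ to $\theta_{i'}$. We compute the expectation in three stages. We sum over the $2^{m-2}$ ways of assigning the other $\theta_l$ to the arcs. We average over their relative positions within the arcs, whose law does not depend on $\theta$. Finally, we integrate over $0\le\theta\le1$ with the weight $\beta(\theta)=\theta^{m_1}(1-\theta)^{m_2}$, where $m_1,m_2$ are the numbers of points assigned to the arcs.

Fix the assignment, the relative positions, and the $\xi_l$ with $l\ne i,i'$. Let $Q_1,Q_2$ be the variances of $Z$ on the two arcs, and write the difference of its means on them as $\xi_i+\xi_0$. Then $Q_1,Q_2\le S^2$ and $|\xi_0|\le S$, and these three quantities do not depend on $\theta$ or $\xi_i$. With $D=|\xi_i+\xi_0|\ge9S$, we have
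\begin{equation}\label{parabola}
Q=D^2\theta(1-\theta)+\theta Q_1+(1-\theta)Q_2=\rho^2-D^2(\theta-\theta_*)^2,
\end{equation}
where
\[
\theta_*=\frac12+\frac{Q_1-Q_2}{2D^2},\qquad
\rho^2=\frac{D^2}4+\frac{Q_1+Q_2}2+\frac{(Q_1-Q_2)^2}{4D^2}.
\]
For $D\ge9S$, these formulae give
\begin{equation}\label{rho}
|\theta_*-\tfrac12|\le\tfrac1{162},\qquad\tfrac12D\le\rho\le\tfrac23D,\qquad\frac{\partial\rho}{\partial D}\ge\frac13.
\end{equation}

Extend the $\theta$ integral from $[0,1]$ to the whole interval $|\theta-\theta_*|\le\rho/D$ on which \eqref{parabola} is nonnegative. This interval lies in $[-1,2]$, where $|\beta|,|\beta''|\le C^m$. On the added pieces, $Q\le\max(Q_1,Q_2)\le S^2$. We put their contribution, with the opposite sign, into $\mathcal R$. Now substitute $\theta=\theta_*+\rho y/D$ and apply Lemma \ref{sphere}. We obtain
\[
t\int_{|\theta-\theta_*|\le\rho/D}J_0(t\sqrt Q)\,\beta(\theta)\,d\theta=\int\sin(t\lambda)\,d\omega'(\lambda),
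\]
where
\[
|\omega'|\le C^mD^{-1}\big(\delta_\rho+\rho^{-1}\mathbf 1_{[0,\rho]}\,d\lambda\big).
\]
We define $\omega$ by multiplying $\omega'$ by $\prod\hat f_l(\xi_l)$, and then summing and averaging over all the data. Clearly $\|\omega\|\le C^m$.

\emph{Local bounds for $\omega$.} Sum first over $\xi_i$, which determines $\xi_{i'}$. Both vectors have length at least $D-2S\ge7D/9$, so $|\hat f_i(\xi_i)\hat f_{i'}(\xi_{i'})|\le CD^{-2a}$. By \eqref{rho}, the condition $\rho\in I$ confines $D$ to an interval of length at most $3|I|$ inside $[j,2j+2]$. By \eqref{gauss}, this allows at most $C(j|I|+j^{2/3})\le2Cj|I|$ values of $\xi_i$. The mass placed on $I$ is therefore at most
\[
C^m\Big(j|I|\cdot j^{-2a-1}+|I|\sum_{\xi_i:\,D\ge j}D^{-2a-2}\Big)\le C^mj^{-2a}|I|,
\]
after enlarging $C$. The remaining sums and averages cost another factor $C^m$, because $\sum\jp\xi^{-a}<\infty$. This proves (1).

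\emph{Bounds for $\mathcal R$.} Each tuple contributes to $\mathcal R$ the factor $t\prod\hat f_l(\xi_l)$ times a superposition, of total mass at most $C^m$, of functions $J_0(t\mu)$ with $0\le\mu\le22S$. The Fourier transform of $t\varphi(t)J_0(t\mu)$ is always $O_\varphi(1)$, and it is $O_\varphi(\jp\lambda^{-3a})$ if $|\lambda|\ge44S$.

It remains to estimate, for $|\lambda|\ge88$, the total weight of the tuples with $S>|\lambda|/44$. In such a tuple, the three longest vectors all have length at least $K=|\lambda|/(88m)$. Bound the coefficient of one of them by $\jp K^{-a}$, and sum freely over the other $m-1$ vectors, which determine it. The total weight is at most
\[
m^3C^m\jp K^{-a}\jp K^{2(2-a)}\le C^m\jp\lambda^{4-3a},
\]
again after enlarging $C$. Since $a\ge9/2$, we have $3a-4\ge2a+\frac12$, and (2) follows.

The decomposition of each tuple does not depend on the $f_l$. Continuity therefore follows from dominated convergence.
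\end{proof}

\subsection{Proof of Theorem \ref{lever}}
Write $u=u_b$. Let $X(\theta)$, $0\le\theta\le1$, be the standard Brownian bridge in $\R^2$. For $s>0$, put
\[
\overline f=\int_0^1f\big(x+\sqrt{2s}\,X(\theta)\big)\,d\theta.
\]
The Fourier transform in $x'$ turns $-\Delta_b$ into $-\Delta_x+\eta_1^2+(\eta_2+u\eta_1)^2$. By the Feynman--Kac formula, the heat kernel of $\Delta_b$ on the diagonal of $\R^4$ is
\begin{multline*}
\frac1{4\pi s}\,\E\int_{\R^2}\exp\Big(-s\big((1+\overline{u^2})\eta_1^2+2\overline u\,\eta_1\eta_2+\eta_2^2\big)\Big)\frac{d\eta}{(2\pi)^2}\\
=\frac1{(4\pi s)^2}\,\E\big(1+\overline{u^2}-\overline u^{\,2}\big)^{-1/2}.
\end{multline*}
We expand the last factor in its binomial series, which converges uniformly for small $\eps$.

If $\sum\xi_l=0$, then $\sum\xi_l\cdot X(\theta_l)=-\int Z\cdot dX$ is a centered Gaussian variable with variance $Q$. Hence the average over $x$ of $\E\,\overline{f_1}\cdots\overline{f_m}$ is
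\[
\sum_{\xi_1+\dots+\xi_m=0}\hat f_1(\xi_1)\cdots\hat f_m(\xi_m)\;\E\,e^{-sQ}.
\]
By \eqref{bessel}, with $s=1/z$, this is $z$ times the Laplace transform of the function $v[f_1,\dots,f_m](2\sqrt\tau)$. Accordingly, define
\[
v_b=1-\tfrac12\widehat{u^2}(0)+\tfrac12v[u,u]
+\sum_{n\ge2}\binom{-1/2}n\sum_{l=0}^n(-1)^l\binom nl\,
v[\underbrace{u^2,\dots,u^2}_{n-l},\underbrace{u,\dots,u}_{2l}].
\]
By \eqref{laplace}, $\mathcal Lw_{b,0}^\flat(z)$ is $z^{-1/2}$ times the integral over $N$ of the diagonal heat kernel at time $1/z$. It therefore equals $(4\pi)^{-2}\vol(N)\,z^{5/2}\mathcal L\mathsf v_b(z)$, which is \eqref{wv}.

Since $a>2$, we have $|\hat u(\xi)|\le C\eps\jp\xi^{-a}$ and $|\widehat{u^2}(\xi)|\le C\eps^2\jp\xi^{-a}$. Both coefficients are real and continuous in $b$. Apply Lemma \ref{multi} to the terms with $n\ge2$. The $n$-th term obeys the bounds of that lemma with $(C\eps)^{2n}$ in place of $C^m$, and $\sum_{n\ge2}(C\eps)^{2n}=O(\eps^4)$. This produces $\omega_b$ and $\mathcal R_b$, where we also include $t(1-\frac12\widehat{u^2}(0))$ in $\mathcal R_b$. Finally, \eqref{ub} and \eqref{quadratic} give the first term of \eqref{tv}. \qed

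\section{Proof of Theorem \ref{prescribe}}\label{proof}

\subsection{Reduction to an equation for measures}

\begin{lemm}\label{reduce}
There is a subordinate family $h_b$ with the following property: if $t\,v_b+h_b$ is smooth on $(0,\infty)$, then $w_{g_b}-W$ is smooth on $\R\setminus\{0\}$.
\end{lemm}

\begin{proof}
Proposition \ref{split} and \eqref{wv} give
\[
Y_{1/2}*w_{g_b}^\flat=\mathsf p*\mathsf v_b+E_b,\qquad
\mathsf p=\frac{\vol N}{(4\pi)^2}\sum_{j=0}^{p-5}c_jY_{-(d-j)/2}.
\]
As $c_0\ne0$, the element $\mathsf p$ has an inverse $\mathsf q=\sum_{l\ge0}q_lY_{(d+l)/2}$ in $\mathcal D'_+$. Here the $q_l$ are the Taylor coefficients of the reciprocal of a polynomial, so they grow at most exponentially. Thus $\mathsf q$ is $\tau_+^{d/2-1}$ times an entire function of $\sqrt\tau$. Our hypothesis says that $d/2-1\ge2k+r+7$, so $\mathsf q\in C^{2k+r+6}(\R)$.

The distribution $E_b-Y_{1/2}*W^\flat$ has order at most $r$, uniformly in $b$. Therefore
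\[
\mathsf h_b=\mathsf q*(E_b-Y_{1/2}*W^\flat)
\]
is locally bounded in $C^{2k+6}=C^{2a+1}$, uniformly in $b$. It is real, and continuous in $b$ as a distribution. So $h_b(t)=t\,\mathsf h_b(t^2/4)$ is subordinate. Finally,
\[
(w_{g_b}-W)^\flat=Y_{-1/2}*\mathsf p*(\mathsf v_b+\mathsf h_b),
\]
and $Y_{-1/2}*\mathsf p$ is singular only at $0$.
\end{proof}

The constants $C_\varphi$ of a subordinate family may grow arbitrarily fast as the support of $\varphi$ tends to $0$ or $\infty$. This does no harm when we work modulo smooth functions.

\begin{lemm}\label{borel}
Let $f_b$ be subordinate. There is a real continuous function $e_b(\lambda)$ on $\mathcal B\times[0,\infty)$ such that $|e_b(\lambda)|\le\jp\lambda^{-2a-1/4}$ and
\[
f_b(t)-\int_0^\infty\sin(t\lambda)\,e_b(\lambda)\,d\lambda\in C^\infty(0,\infty).
\]
\end{lemm}

\begin{proof}
Let $\varphi_l\in C_c^\infty(0,\infty)$, $l\ge1$, be a locally finite partition of unity. Let $f_{b,l}$ be the odd extension of $\varphi_lf_b$. Then $f_{b,l}=\int_0^\infty\sin(t\lambda)e_{b,l}(\lambda)\,d\lambda$, where $e_{b,l}(\lambda)$ is continuous in $(b,\lambda)$ and bounded by $C_l\jp\lambda^{-2a-1/2}$.

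Choose a real even Schwartz function $\psi$ with $0\le\hat\psi\le1$ and $\hat\psi=1$ on $[-1,1]$, and write $\psi_K(t)=K\psi(Kt)$. Choose $K_l$ so large that, for all $b$,
\begin{itemize}
\item $(1-\hat\psi(\lambda/K_l))\,|e_{b,l}(\lambda)|\le2^{-l}\jp\lambda^{-2a-1/4}$;
\item $\psi_{K_l}*f_{b,l}$ has $C^l$ norm at most $2^{-l}$ on the set of $t>0$ with $\dist(t,\supp\varphi_l)\ge1/l$.
\end{itemize}
The second condition can be met because $f_{b,l}$ is bounded uniformly in $b$. Set $e_b=\sum_l(1-\hat\psi(\lambda/K_l))e_{b,l}$. The difference in the statement is then $\sum_l\psi_{K_l}*f_{b,l}$. Each compact subset of $(0,\infty)$ is at distance at least $1/l$ from $\supp\varphi_l$ for all large $l$. So this series converges in $C^\infty(0,\infty)$.
\end{proof}

Apply Lemma \ref{borel} to $f_b=\mathcal R_b+h_b$. Put $c_*=2^{2-2a}c_\Xi$, and define the finite real measure
\[
\varpi_b=2\eps^2\big(\sigma-c_*\lambda^{-2a}\mathbf 1_{\lambda\ge1}\,d\lambda\big)+\omega_b+e_b\,d\lambda.
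\]
The function $\int_1^\infty\sin(t\lambda)\lambda^{-2a}\,d\lambda$ is smooth for $t>0$, by repeated integration by parts. Hence \eqref{tv} becomes
\begin{equation}\label{final}
t\,v_b+h_b\equiv\int\sin(t\lambda)\,d(\eps^2b\,\sigma+\varpi_b)\quad\text{modulo }C^\infty(0,\infty).
\end{equation}
We must choose $b$ so that the right hand side is smooth.

\subsection{Moment matching in the linear system}
Let $I_j=[j,j+1)$, and let $\mathbb P_j$ be the space of real polynomials of degree at most $m_j=\lceil\log j\rceil$.

\begin{lemm}\label{moments}
Let $\varpi$ be a finite real measure on $[0,\infty)$. Suppose that $\int_{I_j}P\,d\varpi=0$ for all large $j$ and all $P\in\mathbb P_j$. Then $\int e^{it\lambda}\,d\varpi(\lambda)$ is smooth on $\R$.
\end{lemm}

\begin{proof}
The contribution of $I_j$ is $e^{itj}A_j(t)$, where $A_j(t)=\int_{I_j}e^{it(\lambda-j)}\,d\varpi$ is entire. For large $j$, Taylor's formula gives $|A_j(t)|\le\|\varpi\|\sum_{n>m_j}|t|^n/n!$. This is $O(j^{-\infty})$ on every disc in $\C$. By Cauchy's estimates, the same holds for all derivatives of $A_j$. The sum over $j$ therefore converges in $C^\infty(\R)$.
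\end{proof}

\begin{lemm}\label{match}
For each sufficiently small $\eps$, there is a $j_0$ such that for every $b\in\mathcal B$ the system
\begin{equation}\label{system}
\int_{I_j}P\,d(\eps^2b'\sigma+\varpi_b)=0,\qquad j\ge j_0,\quad P\in\mathbb P_j,
\end{equation}
has a solution $b'\in\mathcal B$.
\end{lemm}

\begin{proof}
Divide $I_j$ into $\lceil j^{1/4}\rceil$ equal cells. For large $j$, the bound \eqref{omegabound} applies to each cell $I$. Also, \eqref{gauss} gives
\[
\sigma(I)=\big(c_*+O(j^{-1/12})\big)j^{-2a}|I|.
\]
Let $P\in\mathbb P_j$ satisfy $\int_{I_j}|P|\,d\lambda=1$. Markov's inequality on $I_j$ reads $\|P'\|_\infty\le2m_j^2\|P\|_\infty$. It implies $\|P\|_\infty\le8m_j^2$, and hence $\|P'\|_\infty\le16m_j^4$. The oscillation of $P$ on each cell thus tends to $0$ as $j\to\infty$. Summing over the cells, we find that, uniformly in $P$ and $b$,
\begin{align*}
\int_{I_j}|P|\,d\sigma&=(c_*+o(1))j^{-2a},&
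\int_{I_j}P\,(d\sigma-c_*\lambda^{-2a}d\lambda)&=o(j^{-2a}),\\
\Big|\int_{I_j}P\,d\omega_b\Big|&\le(C\eps^4+o(1))j^{-2a},&
\Big|\int_{I_j}Pe_b\,d\lambda\Big|&\le j^{-2a-1/4}.
\end{align*}
Fix $\eps$ with $C\eps^2<c_*/2$. There is then a $j_0$, independent of $b$, such that
\[
\Big|\int_{I_j}P\,d\varpi_b\Big|\le\eps^2\int_{I_j}|P|\,d\sigma,\qquad j\ge j_0,\quad P\in\mathbb P_j.
\]
By the Hahn--Banach theorem, the functional $P\mapsto-\eps^{-2}\int_{I_j}P\,d\varpi_b$ extends to $L^1(I_j,\sigma)$ with norm at most $1$. It is therefore represented by a function $b':\Sigma\cap I_j\to[-1,1]$. Doing this for each $j\ge j_0$, and setting $b'=0$ on $\Sigma\cap[0,j_0)$, we obtain a solution.
\end{proof}

\subsection{Solution of the nonlinear system}
We use the following extension of Kakutani's fixed point theorem.

\begin{theo}[\cite{Fan}]\label{fan}
Let $\mathcal B$ be a nonempty compact convex subset of a Hausdorff locally convex space. Suppose that $\mathcal S$ assigns to each $b\in\mathcal B$ a nonempty convex subset $\mathcal S(b)\subset\mathcal B$, and that the graph of $\mathcal S$ is closed. Then $b\in\mathcal S(b)$ for some $b$.
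\end{theo}

Let $\mathcal S(b)$ be the set of solutions $b'\in\mathcal B$ of \eqref{system}. It is convex, and it is nonempty by Lemma \ref{match}. Each equation in \eqref{system} involves finitely many coordinates of $b'$. It is continuous in $b$ by Theorem \ref{lever} and Lemma \ref{borel}. Hence the graph of $\mathcal S$ is closed, and there is a $b$ with $b\in\mathcal S(b)$.

For this $b$, Lemma \ref{moments} shows that the right hand side of \eqref{final} is smooth. By Lemma \ref{reduce}, $w_{g_b}-W\in C^\infty(\R\setminus\{0\})$. The twisted product in Lemma \ref{start} can be taken arbitrarily close to $g_0$, and $\eps$ can then be taken arbitrarily small. This completes the proof of Theorem \ref{prescribe}, and with it that of Theorem \ref{main}. \qed

\section{Proof of Proposition \ref{rigid}}\label{rigidity}

Lift $g$ to $\R^d$, with deck lattice $\Lambda$. The length in question is
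\[
L=\min\{\dist(x,x+\gamma):x\in\R^d,\ \gamma\in\Lambda\setminus0\}.
\]
If $g$ is sufficiently $C^2$-close to $g_0$, the lifted metric has injectivity radius greater than $2L$. By the method of images, $w_g=w_0+w'$, where $w_0$ is the term $\gamma=0$ and $w'$ is the sum of the others. Both are tempered, and $w'$ vanishes on $(-L,L)$ by finite propagation speed.

We first check that $w_0$ is bounded near $L$. For $0<t<2L$, use the Hadamard parametrix \cite[\S17.4]{Hor} for the kernel of $\sin(t\sqrt{-\Delta})/\sqrt{-\Delta}$:
\[
\sum_{j=0}^{d+3}U_j(x,y)\,Y_{j+1-(d-1)/2}\big(t^2-\dist(x,y)^2\big).
\]
The coefficient $U_0$ has two derivatives fewer than $g$, and each transport equation costs two more. Thus $\Delta U_{d+3}\in C^{d+5}$. The error in the wave equation is a multiple of
\[
(\Delta U_{d+3})\,\big(t^2-\dist(x,y)^2\big)_+^{(d+7)/2},
\]
which is of class $C^m$ with $m=\lfloor d/2\rfloor+3$. By the energy estimate, the time derivative of the remainder is bounded in $H^m_x\subset C^0$, uniformly in $y$. On the diagonal, the parametrix itself is smooth in $t>0$. So $w_0$ is bounded near $L$.

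Suppose that $w_g$ is smooth near $L$. Then $w'$ is bounded near $L$. If $p_s$ denotes the heat kernel of the lifted metric, it follows that, as $s\to0$,
\begin{equation}\label{upper}
\sum_{\gamma\ne0}\int_{\R^d/\Lambda}p_s(x+\gamma,x)\,d\mathrm{vol}_g
=\frac{\jp{w',e^{-t^2/4s}}}{\sqrt{4\pi s}}=O\big(s^{1/2}e^{-L^2/4s}\big).
\end{equation}

On the other hand, the Ricci curvature is bounded below. The Cheeger--Yau theorem \cite{CY} bounds $p_s$ from below by the heat kernel of a hyperbolic space, which is estimated in \cite{DM}. This gives
\[
p_s(x,y)\ge c\,s^{-d/2}e^{-\dist(x,y)^2/4s}\qquad\text{for }s\le1,\quad\dist(x,y)\le2L.
\]
Let $(x_0,\gamma_0)$ realize $L$. The function $\dist(x,x+\gamma_0)^2$ is $C^2$ near its minimum point $x_0$. It is therefore at most $L^2+Cs$ on the ball of radius $\sqrt s$ about $x_0$. All terms on the left of \eqref{upper} are positive, and this ball alone contributes at least $c'e^{-L^2/4s}$. This contradicts \eqref{upper}. \qed

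\end{document}
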